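\documentclass[12pt,leqno]{amsart}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}{Corollary}[thmintro]
\newtheorem*{question}{Question}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defin}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar\partial}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cond}{\operatorname{cond}}
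\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}

\title[Nearly integrable almost complex structures]{Nearly integrable almost complex structures:\\ an $h$-principle and uniform limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an $h$-principle for almost complex structures with an upper bound on the supremum norm of the Nijenhuis tensor. In particular, every almost complex structure on a closed Riemannian manifold is homotopic to structures with arbitrarily small Nijenhuis tensor. These can be kept uniformly bounded while their Nijenhuis tensors tend to zero, even on $4$-manifolds with no complex structure. They cannot, however, converge uniformly to a smooth non-integrable structure.
\end{abstract}
\maketitle

\section{Introduction}

An almost complex structure $J$ on a manifold $X$ comes from a holomorphic atlas exactly when its Nijenhuis tensor
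\[
N_J(u,v)=[u,v]-[Ju,Jv]+J[Ju,v]+J[u,Jv]
\]
vanishes \cite{NN}. In dimension $4$ there are closed almost complex manifolds with no integrable structure \cite{BHPV}, and Yau asked whether this can happen in higher dimensions \cite{Yau}. The existence problem has a quantitative form. Let $X$ be closed, fix a Riemannian metric $g$, and write $\|J\|$ and $\|N_J\|$ for the suprema of $|Ju|$ and $|N_J(u,v)|$ over unit vectors.

\begin{question}
Does every closed almost complex manifold carry almost complex structures for which $\|N_J\|$ is arbitrarily small?
\end{question}

The answer does not depend on $g$, but $g$ has to be fixed, since enlarging the metric makes any Nijenhuis tensor small. A positive lower bound for $\|N_J\|$ would be an obstruction to complex structures.

The closest earlier work is that of Fernandez, Shin and Wilson \cite{FSW}. They gave explicit families with $\|N_J\|\to0$ on some compact quotients of Lie groups of dimension $4$ and $6$, including $4$-manifolds which are not complex. Shin \cite{Shin} used holonomic approximation to obtain approximate integrability along a graph in $X\times\R$. There is also a symplectic version, in which one takes the $L^2$-norm of $N_J$ in the varying metric $\omega(\cdot,J\cdot)$. Its infimum is zero on the Kodaira--Thurston manifold by L\^e and Wang \cite{LW}, see \cite[Section~2]{AD}, and whenever $[\omega]$ is rational by Evans \cite{Evans}. As far as we know, the Question has remained open in every dimension $2n\geq4$. We answer it affirmatively and then discuss the limits of the resulting sequences.

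\subsection{Existence}
Let $\cJ$ be the space of smooth almost complex structures on $X$ with the $C^\infty$-topology.

\begin{thmintro}\label{thmA}
For every $n$ there is a constant $C_n$ such that the following holds for every closed Riemannian $2n$-manifold $X$ and every $\eps>0$.
\begin{enumerate}
\item The inclusion $\{J\in\cJ\mid \|N_J\|<\eps\}\longrightarrow\cJ$ is a weak homotopy equivalence.
\item Every $J\in\cJ$ is homotopic to some $J'\in\cJ$ with
\[
\|N_{J'}\|<\eps\qquad\text{and}\qquad\|J'\|\leq C_n\|J\|.
\]
One can take $J'=F_*\tilde J$, where $\tilde J$ is arbitrarily $C^0$-close to $J$ and $F$ is a diffeomorphism which is isotopic and arbitrarily $C^0$-close to the identity.
\end{enumerate}
\end{thmintro}

\begin{corintro}\label{corA1}
A closed manifold admits almost complex structures with arbitrarily small Nijenhuis tensor if and only if it is almost complex.
\end{corintro}

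The bound on $J'$ does not depend on $\eps$. We may therefore also measure the Nijenhuis tensors in Hermitian metrics, without letting these degenerate.

\begin{corintro}\label{corA2}
Let $(X,J,g)$ be a closed almost Hermitian $2n$-manifold. There are almost Hermitian structures $(J_j,g_j)$ with $J_j$ homotopic to $J$, $\frac12g\leq g_j\leq C_n^2g$ and $\sup|N_{J_j}|_{g_j}\to0$. In particular, the scale-invariant quantities $\operatorname{diam}\cdot\sup|N|$ and $\int_X|N|^{2n}$ have infimum zero on every homotopy class of almost Hermitian structures.
\end{corintro}

The proof starts from an idea of Coelho, Placini and Stelzig \cite{CPS}. They view the Nijenhuis tensor as a fiberwise affine map on $1$-jets, stratify its values by rank, and check ampleness on principal subspaces. Gromov's convex integration \cite{Gromov} then gives an $h$-principle for lower bounds on the rank.

An upper bound on the norm is a convex condition and is not ample. We find ampleness in an auxiliary condition instead: regarded as a bracket, the tensor should have a complex line as an ideal (Lemma~\ref{lem:ample}). The tensors obtained in this way are sums of a tensor of lower rank and a term which can be concentrated in tubes. The tubes can be squeezed without making the tensor larger. A bounded tensor on a sufficiently thin set is then made small by a diffeomorphism which stretches that set, in the manner of Nash and Kuiper \cite{Nash,Kuiper}. Induction on the rank finishes the proof.

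\subsection{Uniform limits}
For open ample relations the $h$-principle is $C^0$-dense. This fails in our situation, so the diffeomorphism $F$ in Theorem~\ref{thmA} cannot be omitted.

\begin{thmintro}\label{thmB}
Let $J$ and $J_j$ be smooth almost complex structures such that $J_j\to J$ and $N_{J_j}\to0$ uniformly. Then $J$ is integrable.
\end{thmintro}

The proof is a short elliptic argument in the spirit of Malgrange \cite{Malgrange}. We include it as a complement to Theorem~\ref{thmA} and make no claim of novelty for it.

\subsection{Structure of the paper}
Section~\ref{sec:existence} deals with existence. We fix conventions in Section~\ref{sec:conv} and construct the stretching diffeomorphisms in Section~\ref{sec:walls}. Theorem~\ref{thmA} is proved in Section~\ref{sec:proofA} and its corollaries in Section~\ref{sec:appl}. Section~\ref{sec:limits} contains the proof of Theorem~\ref{thmB}.

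\section{Existence}\label{sec:existence}

\subsection{Families and moves}\label{sec:conv}
Let $(X,g)$ be a Riemannian $2n$-manifold, not necessarily compact, and fix $k\geq0$. In order to treat families, we work on open sets $U\subseteq\R^k\times X$. All tangent vectors, tensors, metrics and differentials are taken along the fibers $\{p\}\times X$, and depend smoothly on the point of $U$. For part (2) of Theorem~\ref{thmA} one may take $k=0$. We write $\Diff_c(U)$ for the group of time-one maps of fiber-preserving isotopies with compact support in $U$.

An isomorphism $L$ of Euclidean vector spaces acts by $L_*J=LJL^{-1}$ and $L_*N=LN(L^{-1}\cdot,L^{-1}\cdot)$. We use operator norms and put
\[
\cond(L)=|L|\,|L^{-1}|,\qquad \kappa(L)=|L|\,|L^{-1}|^2 .
\]
Both quantities are submultiplicative, and
\begin{equation}\label{eq:push}
|L_*J|\leq\cond(L)\,|J|,\qquad |L_*N|\leq\kappa(L)\,|N| .
\end{equation}
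For a diffeomorphism $F$ we have $N_{F_*J}=F_*N_J$. So only first derivatives of $F$ enter into estimates for $N_{F_*J}$.

\begin{defin}
Let $J$ be an almost complex structure on $U$. A \emph{$\delta$-move} of $J$ in $U$ is a structure $F_*\tilde J$, where $F\in\Diff_c(U)$ displaces points by less than $\delta$, and $\tilde J$ satisfies $|\tilde J-J|<\delta$ and is homotopic to $J$ with compact support in $U$.
\end{defin}

A move of $J$ is homotopic to $J$ with compact support in $U$. Moves in finitely many disjoint open sets can be made simultaneously. Moves can also be composed: if $J'=F_*\tilde J$ is a $\delta$-move of $J$ and $\delta'$ is small enough, then every $\delta'$-move $F'_*\tilde J'$ of $J'$ is a $\delta$-move of $J$. Indeed, it equals $(F'F)_*(F^*\tilde J')$, and $|F^*\tilde J'-\tilde J|\leq\delta'\sup\cond(dF)$.

\subsection{Stretching along walls}\label{sec:walls}
A \emph{wall} in $U$ is a compact set $S\subset U$ near which there is a smooth function $\tau$ with $\tau|_S=0$ and $d\tau\neq0$. Recall that $d$ is the differential along the fibers. For two metrics we write $h\sim_\eta h'$ if $e^{-\eta}h'<h<e^{\eta}h'$.

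\begin{lem}\label{lem:stretch}
Let $g_0,g_1$ be metrics on $U$ with $g_1-g_0$ positive definite, and put $g_t=(1-t)g_0+tg_1$. Let $S$ be a wall in $U$ and $\eta>0$. There is $F\in\Diff_c(U)$, displacing points by less than $\eta$, such that
\begin{enumerate}
\item at each point of $U$ we have $F^*g_0\sim_\eta g_t$ for some $t\in[0,1]$;
\item at each point of $S$ we have $F^*g_0\sim_\eta g_1$.
\end{enumerate}
\end{lem}

\begin{proof}
We carry out the Nash--Kuiper construction in many small steps with shrinking supports. After shrinking $U$ around $S$, we may assume that $\overline U$ is compact, that $g_0,g_1,\tau$ are defined near $\overline U$ with $d\tau\neq0$, and that
\[
g_1-g_0=\sum_{j=1}^q a_j^2\,d\varphi_j^2\qquad\text{on }\overline U.
\]
Here $a_j$ has compact support in a product chart and $\varphi_j$ is a function on that chart. This is Nash's decomposition \cite{Nash}: locally a positive definite form is a combination of squares of linear forms with smooth positive coefficients, and one patches with functions whose squares sum to one.

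Let $\nu$ be a large integer and $s=\nu^{-1/2}$. Starting from $h_0=g_0$, add the forms $s^2a_j^2d\varphi_j^2$ one at a time in cyclic order. This gives metrics $h_0\leq h_1\leq\dots\leq h_{q\nu}=g_1$, each of which differs from some $g_t$ by $O(s^2)$.

\smallskip\noindent\emph{One step.} We claim that for small $s$, every $l\geq1$ and every open $W$ with $S\subset W\subseteq U$, there is $F_l\in\Diff_c(W)$, arbitrarily $C^0$-close to the identity, with
\begin{equation}\label{eq:step}
F_l^*h_{l-1}\sim_{Cs}h_{l-1}\ \text{ on }U,\qquad F_l^*h_{l-1}\sim_{Cs^3}h_l\ \text{ on }S,
\end{equation}
where $C$ does not depend on $s$, $l$ or $W$.

Write $h=h_{l-1}$ and $h_l=h+s^2a^2d\varphi^2$, and work in the chart containing $\supp a$. Norms, inner products and the raising of indices $\sharp$ refer to $h$. Put
\[
b=\sqrt2\,a/|d\tau|,\qquad \theta=b^2\bigl(|d\varphi|^2d\tau-2\langle d\varphi,d\tau\rangle d\varphi\bigr),
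\]
and define $1$-forms depending on two further real variables $\xi,\zeta$ by
\begin{align*}
\alpha_1&=b\,(\sin\xi\;d\tau-\cos\xi\,\sin\zeta\;d\varphi),\\
\alpha_2&=-\tfrac14a^2\sin2\xi\;d\varphi-\tfrac12\cos^2\xi\,\sin\zeta\;\theta .
\end{align*}
Let $\chi\colon W\to[0,1]$ have compact support and equal $1$ near $S$. For $r>0$ set
\[
F_l=\id+r\chi\,(s\alpha_1^\sharp+s^2\alpha_2^\sharp),\qquad\text{with }\xi=\varphi/r,\ \zeta=\tau/r .
\]
Then $F_l=\id+O(r)$ and
\[
dF_l=I+\chi(sP_1+s^2P_2)+O(r),\qquad P_jw=d\varphi(w)\,\del_\xi\alpha_j^\sharp+d\tau(w)\,\del_\zeta\alpha_j^\sharp .
\]
Since $g_0\leq h\leq g_1$, the $P_j$ are bounded independently of $s,l,W,r$. The terms $O(r)$ depend on $s,l,W$, but we choose $r$ last. Thus $dF_l=I+O(s)$. For small $s$ the straight line from $\id$ to $F_l$ is an isotopy supported in $\supp\chi\cap\supp a$, and the first half of \eqref{eq:step} holds.

On $S$ we have $\chi=1$ and $\zeta=0$, so $P_1w=b\cos\xi\,(d\varphi(w)d\tau^\sharp-d\tau(w)d\varphi^\sharp)$. For every vector $w$ at a point of $S$ we obtain
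\begin{align*}
h(P_1w,w)&=0,\\
h(P_1w,P_1w)&=2a^2\cos^2\xi\;d\varphi(w)^2+\cos^2\xi\;\theta(w)d\tau(w),\\
2h(P_2w,w)&=-a^2\cos2\xi\;d\varphi(w)^2-\cos^2\xi\;\theta(w)d\tau(w).
\end{align*}
Hence $F_l^*h=h+s^2a^2d\varphi^2+O(s^3)+O(r)$ on $S$. This proves the claim.

\smallskip\noindent\emph{Iteration.} Put $G_0=\id$ and $W_0=U$. Given $G_{l-1}$ and an open set $W_{l-1}\supset S$, choose $F_l\in\Diff_c(W_{l-1})$ as in \eqref{eq:step} and put
\[
G_l=G_{l-1}\circ F_l,\qquad W_l=\{G_l^*g_0\sim_{(l+1)Cs^3}h_l\}\subseteq U .
\]
Since $F_l$ preserves $W_{l-1}$, we have $G_l^*g_0\sim_{lCs^3}F_l^*h_{l-1}$ on $W_{l-1}$. By \eqref{eq:step}, the open set $W_l$ contains $S$, and $G_l^*g_0\sim_{lCs^3+Cs}h_{l-1}$ on $W_{l-1}$. Outside $W_{l-1}$ we have $G_l^*g_0=G_{l-1}^*g_0$. Finally $ls^3\leq qs$ for $l\leq q\nu$. So $F=G_{q\nu}$ has the required properties when $\nu$ is large.
\end{proof}

The following consequence is a smooth relative of the quasiconformal snowflake constructions of Bishop \cite{Bishop} and David--Toro \cite{DT}. Its point is that the bounds away from the walls do not deteriorate as the stretching increases.

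\begin{cor}\label{cor:walls}
Let $S$ be a finite union of walls in $U$ and $\eta>0$. There is $G\in\Diff_c(U)$, displacing points by less than $\eta$, with
\[
\cond(dG)<1+\eta\ \text{ and }\ \kappa(dG)<1+\eta\ \text{ on }U,\qquad \kappa(dG)<\eta\ \text{ on }S .
\]
\end{cor}

\begin{proof}
If $G^*g\sim_{\eta'}c^2g$ at a point, then $\cond(dG)<e^{\eta'}$ and $\kappa(dG)<e^{3\eta'/2}/c$ there. For one wall we therefore apply Lemma~\ref{lem:stretch} with $g_0=g$, with $g_1$ a large multiple of $g$, and with $\eta'$ small.

For walls $S_1,\dots,S_q$, choose successively such a map $G_j$ for the wall $G_{j-1}\cdots G_1(S_j)$, with a small constant $\eta''$ in place of $\eta$. For $G=G_q\cdots G_1$, both $\cond(dG)$ and $\kappa(dG)$ are less than $(1+\eta'')^q$ everywhere, and $\kappa(dG)<\eta''(1+\eta'')^{q-1}$ on each $S_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}\label{sec:proofA}

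\subsubsection{Reducible structures}
Our local constructions leave a collar in which the Nijenhuis tensor is not small. What matters is that it stays bounded as the collar becomes thin.

\begin{defin}\label{def:red}
An almost complex structure $J$ on $U$ is \emph{$(\eps,\Lambda)$-reducible} if there is a constant $M$ with the following property. For every open $U'\subseteq U$, compact $K\subset U'$ and $\delta>0$, there is a $\delta$-move $J'$ of $J$ in $U'$ with
\[
|J'|\leq\Lambda+\delta\ \text{ and }\ |N_{J'}|\leq M\ \text{ on }U',\qquad |N_{J'}|\leq\eps+\delta\ \text{ on }K .
\]
\end{defin}

\begin{lem}\label{lem:patch}
Let $J$ be an almost complex structure on $U$ with $|J|\leq\Lambda$. Let $K\subset U$ be compact, and assume that $|N_J|\leq M_0$ on $U\setminus K$, where $M_0\geq\eps$. Suppose that $J$ is $(\eps,\Lambda)$-reducible on a neighborhood of each point of $K$. Then for every $\delta>0$ there is a $\delta$-move $J'$ of $J$ in $U$ with
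\[
|J'|\leq\Lambda+\delta\ \text{ and }\ |N_{J'}|\leq M_0+\delta\ \text{ on }U,\qquad |N_{J'}|\leq\eps+\delta\ \text{ on }K .
\]
\end{lem}

\begin{proof}
In a product chart $(p,x)$, use the coordinates $x_1,\dots,x_{2n},x_1+p_1,\dots,x_1+p_k$. Each of them has non-zero differential along the fibers, so the faces of a coordinate box are walls. Cover $K$ by open boxes $Q_1,\dots,Q_q$ of this kind, relatively compact in $U$, on which $J$ is $(\eps,\Lambda)$-reducible. Put
\[
Q=\bigcup_j\overline{Q_j},\qquad S=\bigcup_j\del Q_j,\qquad U_j=Q_j\setminus\bigcup_{l<j}\overline{Q_l}.
\]
The open sets $U_j$ are disjoint and cover $Q\setminus S$. Let $M$ be a constant as in Definition~\ref{def:red} for all the $Q_j$, which also bounds $|N_J|$ on $Q$.

Now let $\eta>0$ and take $G$ from Corollary~\ref{cor:walls}. The set $W=\{\kappa(dG)<\eta\}$ is an open neighborhood of $S$. The compact set $Q\setminus W$ is covered by the disjoint open sets $U_j$, so each $K_j=U_j\setminus W$ is compact. Make an $\eta$-move in each $U_j$ as in Definition~\ref{def:red}, for the compact set $K_j$. Call the result $J_1$ and put $J'=G_*J_1$.

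Then $J'$ is a $2\eta$-move of $J$. By \eqref{eq:push}, we have $|J'|\leq(1+\eta)(\Lambda+\eta)$ and
\[
|N_{J'}|\circ G\leq
\begin{cases}
\eta M&\text{on }Q\cap W,\\
(1+\eta)(\eps+\eta)&\text{on }Q\setminus W,\\
(1+\eta)M_0&\text{on }U\setminus Q .
\end{cases}
\]
For small $\eta$ we also have $G^{-1}(K)\subset Q$. Since $M$ was chosen before $\eta$, the lemma follows.
\end{proof}

\subsubsection{The formal Nijenhuis tensor}
Until Section~\ref{sec:hp} we take $X=V=\C^n$ with the Euclidean metric and standard basis $e_1,\dots,e_n$. As in \cite{CPS}, we consider the space $\cH$ of pairs $(J,N)$, here at a single point. Thus $J$ is a linear complex structure on the real vector space $V$, and $N\colon V\times V\to V$ is skew-symmetric and $J$-antilinear in each argument. Evaluating on constant vector fields gives $N_J=\NN(J,dJ)$, where
\[
\NN(J,\lambda)(u,v)=\bigl(J\lambda(u)-\lambda(Ju)\bigr)v-\bigl(J\lambda(v)-\lambda(Jv)\bigr)u .
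\]
The pair $(J,\NN(J,\lambda))$ lies in $\cH$ whenever all $\lambda(u)$ anticommute with $J$.

Let $\mathcal B$ be the space of antilinear endomorphisms of $\C^n$, with complex scalars acting on the values. For $B\in\mathcal B$ put $(d\bar z_1\wedge B)(u,v)=\bar u_1Bv-\bar v_1Bu$. If $\beta$ is a $\mathcal B$-valued function of $z_1$ alone, then $\lambda=[i,d\beta]=2i\,d\beta$ satisfies $i\lambda(u)-\lambda(iu)=-4\bar u_1\,\del\beta/\del\bar z_1$. Therefore
\begin{equation}\label{eq:dbar}
\NN(i,[i,d\beta])=-4\,d\bar z_1\wedge\frac{\del\beta}{\del\bar z_1}.
\end{equation}
In particular, changing a $1$-jet within the principal subspace for the hyperplane $\operatorname{Re}z_1=0$ changes its Nijenhuis tensor by an arbitrary term $d\bar z_1\wedge B$.

\begin{defin}
Let $\cE(\eps,\Lambda)$ be the union of all open sets $\cO\subseteq\cH$ with the following property: every almost complex structure $J$ on an open subset of $\R^k\times V$ for which $(J,N_J)$ takes values in $\cO$ is $(\eps,\Lambda)$-reducible.
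\end{defin}

This set plays the part of the iterated convex hulls in \cite{Gromov,MS}. It is open and increases with $\eps$ and $\Lambda$. Using the trivial move, and \eqref{eq:push} respectively, we see that
\begin{gather}
\{(J,N)\in\cH\mid |J|<\Lambda,\ |N|<\eps\}\subseteq\cE(\eps,\Lambda),\label{eq:triv}\\
L_*\cE(\eps,\Lambda)\subseteq\cE\bigl(\kappa(L)\eps,\cond(L)\Lambda\bigr)\qquad\text{for }L\in GL_\R(V).\label{eq:lin}
\end{gather}
The next lemma is the convex integration step. Let $T=V/\Z[i]^n$.

\begin{lem}\label{lem:periodic}
Let $(i,N)\in\cH$ and $L\in GL_\R(V)$. Let $B\colon\C/\Z[i]\to\mathcal B$ be smooth with mean zero, and let $(\Phi_t)_{t\in[0,1]}$ be an isotopy of $T$ with $\Phi_0=\id$. Suppose that for all $y\in T$ and all $t$,
\[
\cond(L\,d\Phi_t(y))<\Lambda\qquad\text{and}\qquad \bigl(L\,d\Phi_1(y)\bigr)_*\bigl(i,\,N+d\bar z_1\wedge B(y_1)\bigr)\in\cE(\eps,\Lambda).
\]
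Then $L_*(i,N)\in\cE(\eps,\Lambda)$.
\end{lem}

\begin{proof}
Since $B$ has mean zero, Fourier series give a smooth periodic $\beta$ with $-4\,\del\beta/\del\bar z_1=B$. Define a continuous map $\Psi\colon\cH\times[0,1]\times T\to\cH$ by
\[
\Psi(J',N',t,y)=\bigl(L\,d\Phi_t(y)\bigr)_*\bigl(J',\,N'+t\,\NN(J',[J',d\beta(y)])\bigr).
\]
By \eqref{eq:dbar} and the hypotheses, $(i,N)$ has a relatively compact open neighborhood $\cO$ such that the first component of $\Psi$ has norm less than $\Lambda$ on $\overline\cO\times[0,1]\times T$, and $\Psi(\overline\cO\times\{1\}\times T)\subset\cE(\eps,\Lambda)$. Choose $M_0\geq\eps$ larger than the norm of the second component on $\overline\cO\times[0,1]\times T$.

Let $J$ be a structure on an open set $U\subseteq\R^k\times V$ with $(J,N_J)$ in $\cO$. We show that $L_*J$ is $(\eps,\Lambda)$-reducible with $M=M_0+1$. The argument applies equally to every open subset of $U$, so we only treat $U$ itself. Let $K\subset U$ be compact and $\delta>0$. Choose $\chi\colon U\to[0,1]$ with compact support and equal to $1$ near $K$. Lift the isotopy to $V$, so that $\Phi_t-\id$ is periodic. For $r>0$ put
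\[
\tilde J=e^{-r\chi\beta(x/r)}\,J\,e^{r\chi\beta(x/r)},\qquad F(p,x)=\bigl(p,\,r\,\Phi_{\chi(p,x)}(x/r)\bigr).
\]
As $r\to0$ we have
\begin{align*}
\tilde J&=J+O(r),& d\tilde J&=dJ+\chi\,[J,(d\beta)(x/r)]+O(r),\\
F&=\id+O(r),& dF&=(d\Phi_\chi)(x/r)+O(r),
\end{align*}
and all error terms vanish outside $\supp\chi$. For small $r$, the map $F$ is on each fiber a local diffeomorphism of $V$ which is the identity outside a compact set. It is thus a covering, and hence a diffeomorphism. Replacing $\chi$ by $t\chi$ shows that $F\in\Diff_c(U)$ and that $\tilde J$ is homotopic to $J$ with compact support.

Consequently $J_1=(LF)_*\tilde J$ is a $\delta$-move of $L_*J$ in $LU$ for small $r$, and
\[
(J_1,N_{J_1})\circ LF=\Psi(J,N_J,\chi,x/r)+O(r).
\]
For small $r$ it follows that $|J_1|\leq\Lambda$ and $|N_{J_1}|\leq M_0$ on $LU$. Moreover $\chi=1$ on $F^{-1}(K)$, so $(J_1,N_{J_1})$ maps $LK$ into the open set $\cE(\eps,\Lambda)$. Hence $J_1$ is $(\eps,\Lambda)$-reducible near each point of $LK$. Fix such an $r$, apply Lemma~\ref{lem:patch} to $J_1$ with a sufficiently small $\delta'\leq\min(\delta,1)$, and compose the two moves.
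\end{proof}

\subsubsection{Induction on the rank}
For $(i,N)\in\cH$, the set $\ker N=\{u\mid N(u,\cdot)=0\}$ is a complex subspace of $V$. We write $\rk N$ for its complex codimension. Note that the rank in \cite{CPS} is instead the dimension of the image.

\begin{lem}\label{lem:ample}
Let $(i,N)\in\cH$ with $\ker N\subseteq\{z_1=0\}$. There is a smooth loop $B\colon\R/\Z\to\mathcal B$ with mean zero such that, for every $s$,
\[
N+d\bar z_1\wedge B(s)=(L_s)_*\bigl(N_s'+d\bar z_1\wedge(\ell_s'\otimes e_1)\bigr).
\]
Here $L_s$ is complex linear with $\cond(L_s)\leq2n$, the functional $\ell'_s$ is antilinear, and $(i,N_s')\in\cH$ satisfies $e_1\in\ker N'_s$ and $\rk N_s'<\rk N$.
\end{lem}

\begin{proof}
For $v\in V$ with $v_1=1$, let $\pi u=u-u_1v$ and $N_v=N(\pi\cdot,\pi\cdot)$. Then $\ker N_v$ contains $\ker N\oplus\C v$. Expanding by antilinearity and skew-symmetry gives
\[
N_v=N-d\bar z_1\wedge N(v,\cdot).
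\]
Write $N(e_1,\cdot)=\sum_j\ell_j\otimes e_j$ with antilinear functionals $\ell_j$, and put
\[
v(s)=\sum_{j=1}^ne^{2\pi i(j-1)s}e_j,\qquad \ell(s)=\sum_{j=1}^ne^{-2\pi i(j-1)s}\ell_j .
\]
Both $\ell(s)\otimes v(s)$ and $N(v(s),\cdot)$ have mean $N(e_1,\cdot)$. So their difference $B(s)=\ell(s)\otimes v(s)-N(v(s),\cdot)$ has mean zero, and
\[
N+d\bar z_1\wedge B(s)=N_{v(s)}+d\bar z_1\wedge\bigl(\ell(s)\otimes v(s)\bigr).
\]
Let $L_s$ send $e_1$ to $v(s)$ and fix $e_2,\dots,e_n$. It preserves the coordinate $z_1$, and $|L_s^{\pm1}|\leq1+\sqrt{n-1}\leq\sqrt{2n}$. Take $N'_s=(L_s^{-1})_*N_{v(s)}$ and $\ell_s'=\ell(s)\circ L_s$.
\end{proof}

We now treat the tensors produced by this lemma. The construction gains a factor of two and is then repeated inside the tubes only. This is what keeps the almost complex structures bounded.

\begin{lem}\label{lem:squeeze}
Let $d\geq0$ and $\Lambda\geq1$. Suppose that $(i,N')\in\cE(\eps,\Lambda)$ for all $\eps>0$ whenever $\rk N'\leq d$. Then there is a constant $C\geq1$, depending only on $n$, such that
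\[
(i,N'+P)\in\cE(\eps,C\Lambda)\qquad\text{for all }\eps>0
\]
whenever $\rk N'\leq d$, $e_1\in\ker N'$ and $P=d\bar z_1\wedge(\ell\otimes e_1)$ with $\ell$ antilinear.
\end{lem}

\begin{proof}
Call such pairs $(N',P)$ admissible. We may assume $\ell(e_1)=0$, since subtracting a multiple of $d\bar z_1$ from $\ell$ does not change $P$. For $D=\operatorname{diag}(\gamma,1,\dots,1)$ with $0<\gamma<1$ we then have
\begin{equation}\label{eq:D}
D_*i=i,\qquad D_*P=P,\qquad D_*N'=D\circ N',\qquad |D\circ N'|\leq|N'| .
\end{equation}

\smallskip\noindent\emph{The diffeomorphisms.} Let $\Delta=\{|z|\leq\frac14\}\subset\C/\Z[i]$. Fix a smooth function $\rho\geq0$ on $\C/\Z[i]$ with mean one and support in $\Delta$, and put $c=2\max\rho>2$. Let $\cL$ be the compact set of all $L\in GL_\R(V)$ with $|L|\leq2$ and $|L^{-1}|\leq2$.

Given $L\in\cL$, apply Lemma~\ref{lem:stretch} on $T$, without parameters, to
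\[
g_0=L^*g,\qquad g_1=c^2g,\qquad S=\{z_1=0\},\qquad \eta=1 .
\]
We obtain a diffeomorphism $G$ of $T$, isotopic to the identity, such that $c^{-1}L\,dG$ lies in the interior of $\cL$ along $S$. The same then holds on $\{|z_1|\leq\gamma/4\}$ for some $\gamma\in(0,1)$. Let $\sigma$ be a diffeomorphism of $\C/\Z[i]$, isotopic to the identity, with $\sigma(z)=\gamma z$ near $\Delta$. Choose an isotopy $\Phi_t$ from the identity to $\Phi_1=G\circ(\sigma\times\id)$. By construction,
\begin{equation}\label{eq:tube}
L\,d\Phi_1(y)=L_y\circ cD\quad\text{with }L_y\in\operatorname{int}\cL,\qquad\text{whenever }y_1\in\Delta .
\end{equation}
For fixed $\Phi_1$ and $D$ this is an open condition on $L$. So finitely many such isotopies serve for all $L\in\cL$. Choose $C$ larger than $\cond(L\,d\Phi_t(y))$ for these isotopies and all $L\in\cL$, $t$ and $y$. It depends only on $n$.

\smallskip\noindent\emph{The iteration.} Fix $\eps>0$. For $a>0$ consider the statement
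\[
(*_a)\qquad L_*(i,N'+P)\in\cE(\eps,C\Lambda)\ \text{ for all }L\in\cL\text{ and all admissible pairs with }|N'|,|P|\leq a .
\]
It holds for small $a$ by \eqref{eq:push} and \eqref{eq:triv}. We show that $(*_a)$ implies $(*_{2a})$, which proves the lemma.

Let $L\in\cL$ and $|N'|,|P|\leq2a$. We apply Lemma~\ref{lem:periodic} with an isotopy from our finite list satisfying \eqref{eq:tube}, and with $B=(\rho-1)\,\ell\otimes e_1$. Its first hypothesis holds by the choice of $C$. For the second, note that
\[
N'+P+d\bar z_1\wedge B(y_1)=N'+\rho(y_1)P .
\]
If $y_1\notin\Delta$, this tensor is $N'$. Since $(i,N')\in\cE(\eps',\Lambda)$ for every $\eps'>0$, its image under $L\,d\Phi_1(y)$ lies in $\cE(\eps,C\Lambda)$ by \eqref{eq:lin}. If $y_1\in\Delta$, then \eqref{eq:D} and \eqref{eq:tube} give
\[
\bigl(L\,d\Phi_1(y)\bigr)_*\bigl(i,N'+\rho(y_1)P\bigr)=(L_y)_*\bigl(i,\ c^{-1}D\circ N'+c^{-1}\rho(y_1)P\bigr).
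\]
The two summands on the right form an admissible pair and have norm at most $a$. So this element lies in $\cE(\eps,C\Lambda)$ by $(*_a)$.
\end{proof}

\begin{prop}\label{prop:all}
There is a constant $\Lambda_n\geq2$, depending only on $n$, such that every $(i,N)\in\cH$ lies in $\cE(\eps,\Lambda_n)$ for all $\eps>0$.
\end{prop}

\begin{proof}
With $C$ from Lemma~\ref{lem:squeeze}, put $\Lambda_d=2(2nC)^d$. We show by induction on $d$ that $(i,N)\in\cE(\eps,\Lambda_d)$ for all $\eps>0$ if $\rk N\leq d$. For $d=0$ we have $N=0$, and this is \eqref{eq:triv}.

Let $\rk N=d+1$. After a unitary change of coordinates, $\ker N\subseteq\{z_1=0\}$. Take $B$ from Lemma~\ref{lem:ample}. By Lemma~\ref{lem:squeeze} and \eqref{eq:lin}, the pair $(i,N+d\bar z_1\wedge B(s))$ lies in $\cE(\eps,\Lambda_{d+1})$ for all $s$ and all $\eps>0$. Now apply Lemma~\ref{lem:periodic} to the function $B(\operatorname{Re}z_1)$, with $L=I$ and $\Phi_t=\id$.
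\end{proof}

\subsubsection{The $h$-principle}\label{sec:hp}
Let $(X,g)$ be closed, let $J$ be an almost complex structure on an open subset of $\R^k\times X$, and let $(p,x)$ be a point of this subset. Put $m=|J(p,x)|\geq1$. We claim that, for every $\eps'>0$,
\begin{equation}\label{eq:local}
J\text{ is }(\eps',2\Lambda_nm)\text{-reducible on some neighborhood of }(p,x).
\end{equation}
At $(p,x)$, the Hermitian inner product $g'=\frac12(g+g(J\cdot,J\cdot))$ satisfies $\frac12g\leq g'\leq m^2g$. Choose a chart $\psi$ of $X$ near $x$ whose differential at $x$ takes $(J,g')$ to the standard Hermitian structure of $\C^n$.On a small neighborhood, $\cond(d\psi^{-1})\leq2m$ and $\kappa(d\psi^{-1})\leq\kappa_0$ for some constant $\kappa_0$, both computed with respect to $g$. By Proposition~\ref{prop:all}, the structure $\psi_*J$ is $(\eps'/\kappa_0,\Lambda_n)$-reducible near $(p,\psi(x))$. Transporting the moves back to $X$ and using \eqref{eq:push} proves \eqref{eq:local}.

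For part (2) of Theorem~\ref{thmA}, take $k=0$ and $\eps'=\eps/2$. Apply Lemma~\ref{lem:patch} with $\eps'$ in place of $\eps$, and with $U=K=X$, $M_0=\eps'$ and $\Lambda=2\Lambda_n\|J\|$. For every $\delta<\min(\eps',1)$ we get a $\delta$-move $J'$ of $J$ with $\|N_{J'}\|<\eps$ and $\|J'\|\leq3\Lambda_n\|J\|$. So we may take $C_n=3\Lambda_n$.

For part (1), write $\cJ_\eps=\{J\in\cJ\mid\|N_J\|<\eps\}$. By part (2), it meets every path component of $\cJ$. It remains to deform any map $(D^k,\del D^k)\to(\cJ,\cJ_\eps)$ into $\cJ_\eps$ through maps of pairs. Since $\cJ_\eps$ is open, we may assume that the map is given by a smooth family $J$ on $D^k\times X$.

There are $0<\eps'<\eps$ and a closed disk $D'\subset\operatorname{int}D^k$ such that $|N_J|\leq\eps'$ outside $D'\times X$. By \eqref{eq:local}, Lemma~\ref{lem:patch} applies with $\eps'$ in place of $\eps$ and
\[
U=\operatorname{int}D^k\times X,\qquad K=D'\times X,\qquad M_0=\eps',\qquad\Lambda=2\Lambda_n\max|J| .
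\]
For $\delta<\eps-\eps'$ it gives a family in $\cJ_\eps$ which is homotopic to $J$ relative to $\del D^k$. This completes the proof of Theorem~\ref{thmA}.\qed

\subsection{Applications and examples}\label{sec:appl}
Corollary~\ref{corA1} is immediate from Theorem~\ref{thmA}.

\begin{proof}[Proof of Corollary~\ref{corA2}]
Since $J$ is orthogonal, $\|J\|=1$. Theorem~\ref{thmA} gives structures $J_j$ homotopic to $J$ with $\|J_j\|\leq C_n$ and $\|N_{J_j}\|\to0$. The metrics $g_j=\frac12(g+g(J_j\cdot,J_j\cdot))$ are Hermitian for $J_j$ and satisfy $\frac12g\leq g_j\leq C_n^2g$. Their norms, diameters and volumes are therefore uniformly comparable to those of $g$.
\end{proof}

\begin{ex}\label{ex}
Let $X$ be the connected sum of three copies of $\C P^2$. It has Euler characteristic $5$ and signature $3$. The characteristic class $(3,3,1)\in H^2(X;\Z)$ has square $19=2\cdot5+3\cdot3$, so $X$ is almost complex by Wu's criterion. A complex structure with this orientation would violate the Bogomolov--Miyaoka--Yau inequality $c_1^2\leq3c_2$. With the opposite orientation it would violate Noether's formula, see \cite{BHPV}. Thus $X$ is not complex. Nevertheless, every homotopy class of almost complex structures on $X$ contains a uniformly bounded sequence whose Nijenhuis tensors tend uniformly to zero.
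\end{ex}

\begin{rem}
The construction gives no bounds on derivatives of $J'$ or $N_{J'}$. We do not know whether Corollary~\ref{corA1} remains true for the $C^1$-norm of the Nijenhuis tensor.
\end{rem}

\section{Uniform limits}\label{sec:limits}

\subsection{Preliminaries}
Let $J$ be a structure on an open subset of $\C^n$ which is uniformly close to $i$. Write $\del_a=\del/\del z_a$ and $\del_{\bar a}=\del/\del\bar z_a$. The $(0,1)$-vectors of $J$ have a unique frame of the form $Z_a=\del_{\bar a}+\sum_b\mu_a^b\del_b$, and $\mu$ is a smooth function of the pointwise value of $J$. We have
\[
[Z_a,Z_c]=\sum_bR_{ac}^b\,\del_b,\qquad R_{ac}^b=Z_a\mu_c^b-Z_c\mu_a^b .
\]
Since $N_J(Z_a,Z_c)$ is four times the $(1,0)$-part of $[Z_a,Z_c]$, the pointwise norms of $R$ and $N_J$ are uniformly comparable.

\subsection{Proof of Theorem~\ref{thmB}}
Choose coordinates centered at a given point, with $J(0)=i$. Let $m_a^b$ be the linear part at $0$ of the coefficient $\mu_a^b$ of $J$, and put $m^b=\sum_am_a^b\,d\bar z_a$. To prove $N_J(0)=0$, we must show that $\delbar m^b=0$ for each $b$.

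Choose $r_j\to0$ with $\sup|J_j-J|=o(r_j)$, and pull $J_j$ back to the unit ball by $z\mapsto r_jz$. We drop the index $j$. The rescaled structures satisfy, uniformly on the ball,
\[
\mu=r\,(m+o(1)),\qquad R=o(r).
\]
Fix $b$. Since $\mu$ is uniformly small, the Lax--Milgram theorem gives a solution $f=z_b+r\phi$ of
\[
\sum_a\del_a(Z_af)=0
\]
with $\phi$ bounded in $H^1_0$ independently of $j$. By elliptic regularity, $f$ is smooth in the interior. The form $\psi=r^{-1}\sum_a(Z_af)\,d\bar z_a$ satisfies
\begin{equation}\label{eq:psi}
\psi=m^b+\delbar\phi+o(1)\quad\text{in }L^2,\qquad \delbar^*\psi=0 .
\end{equation}
In particular it is bounded in $L^2$. Moreover,
\begin{equation}\label{eq:curl}
Z_a\psi_c-Z_c\psi_a=r^{-1}[Z_a,Z_c]f\longrightarrow0\quad\text{in }L^2 .
\end{equation}

Compactly supported $(0,1)$-forms $\alpha$ on $\C^n$ satisfy $\|\nabla\alpha\|_{L^2}\leq C(\|\delbar\alpha\|_{L^2}+\|\delbar^*\alpha\|_{L^2})$. Apply this to $\chi\psi$, where $\chi$ is a fixed cut-off function. By \eqref{eq:psi}, \eqref{eq:curl} and $\mu=O(r)$,
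\[
\|\nabla(\chi\psi)\|_{L^2}\leq C'+C'r\,\|\nabla(\chi\psi)\|_{L^2}.
\]
Thus $\psi$ is bounded in $H^1_{\mathrm{loc}}$. Using \eqref{eq:curl} and $\mu=O(r)$ once more, we get $\delbar\psi\to0$ in $L^2_{\mathrm{loc}}$. On the other hand, \eqref{eq:psi} gives $\delbar\psi\to\delbar m^b$ as distributions. Hence $\delbar m^b=0$. So $N_J$ vanishes everywhere, and $J$ is integrable by \cite{NN}.\qed

\end{document}
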